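\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\wti}{\widetilde}
\newcommand{\hatt}{\widehat}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\adj}{adj}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
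\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Periodic matrix-valued Hamiltonian systems]{On the Inverse Spectral
Problem for Periodic Matrix-Valued Hamiltonian Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 34A55, 34B20; Secondary 34L40, 35Q55, 37K15}
\keywords{Hamiltonian systems, Weyl--Titchmarsh theory, Floquet
determinants, isospectral sets, matrix nonlinear Schr\"odinger equation}

\begin{abstract}
We characterize the Floquet determinants of all self-adjoint Dirac-type
and Schr\"odinger operators with periodic, square integrable, matrix-valued
potentials. For a dense $G_\delta$ of Dirac potentials we show that the
isospectral set is, modulo constant unitary conjugations, a torus on which
the defocusing matrix nonlinear Schr\"odinger flow is linear.
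\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Clark and Gesztesy developed the Weyl--Titchmarsh theory of \cite{CG02} and
\cite{CG04} as a foundation for the inverse spectral theory of matrix-valued
Hamiltonian systems and its applications to nonabelian integrable equations.
In the sequel \cite{CGR05}, they and Renger single out the isospectral sets
of periodic systems as a basic open problem. The model is the scalar periodic
theory, which has three parts: \\
$(i)$ The characterization of the spectral data (Marchenko and Ostrovskii
\cite{MO75} for Hill operators, Misyura \cite{Mi78} for Dirac operators). \\
$(ii)$ The identification of isospectral sets with tori (McKean and
Trubowitz \cite{MT76}; see \cite{GK14} for Dirac operators). \\
$(iii)$ The linearization of the associated nonlinear flows, and hence their
almost periodicity in time (\cite{GK14}, \cite{MT76}). \\
This paper establishes $(i)$ for all matrix-valued Dirac-type and
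Schr\"odinger operators with square integrable periodic potentials, and
$(ii)$ and $(iii)$ for generic Dirac-type operators of this kind.

We first recall what is known in the matrix case. Borg-type theorems were
proved in \cite{CG02}, \cite{CGHL00}, and \cite{CGR05}, and classes of
finite-band potentials were constructed in \cite{GS03}. These results concern
spectra of uniform maximal multiplicity, which is an exceptional situation for
periodic matrix potentials. For general potentials, Carlson \cite{Ca00}
proved compactness of isospectral sets, while Chelkak and Korotyaev
\cite{CK06} and Korotyaev \cite{Ko08} developed the direct theory, with
asymptotics and trace formulas. Periodic difference operators lead to
algebraic curves. For them we refer to van Moerbeke and Mumford \cite{MM79},
and to Vinnikov \cite{Vi93} for the role of self-adjointness in determinantal
representations of curves. Schmidt \cite{Sc96} treats spectral curves of
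infinite genus for first-order systems whose leading coefficient has simple
eigenvalues, which excludes Dirac-type systems of size greater than two.

The scalar proofs rest on conformal maps onto comb domains and on Dirichlet
eigenvalues moving in spectral gaps. Neither tool is available here, since the
spectral multiplicity varies along the real line and the Floquet multipliers
have nonreal branch points, in general infinitely many. To our knowledge,
no characterization of the spectral data was known for matrix potentials.

We consider the following systems. Let $m_\pm\in\bbN$ and $n=m_++m_-$, and
let $\calQ=L^2(\bbR/\bbZ)^{m_+\times m_-}$. For $q\in\calQ$, the Dirac-type
Hamiltonian system is
\begin{equation}\label{1.1}
\Psi'=(izj+Q(x))\Psi, \quad
j=\begin{pmatrix} I_{m_+}&0\\0&-I_{m_-}\end{pmatrix}, \quad
Q=\begin{pmatrix}0&q\\q^*&0\end{pmatrix}.
\end{equation}
Let $Y(x,z)$ be its fundamental matrix with $Y(0,z)=I$. The monodromy matrix
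and the \emph{Floquet determinant} are
\begin{equation}\label{1.2}
T_q(z)=Y(1,z), \quad D_q(z,w)=\det(w-T_q(z)).
\end{equation}
For $|w|=1$, the zeros of $D_q(\cdot,w)$ are the eigenvalues of the
self-adjoint problem with boundary condition $\Psi(1)=w\Psi(0)$. The
\emph{isospectral set} of $q$ is $\calI(q)=\{q'\in\calQ\,|\,D_{q'}=D_q\}$.
It is invariant under the action $q\mapsto u_+qu_-^*$ of the group
$\calG=U(m_+)\times U(m_-)$.

Section \ref{s2} contains the direct theory. The roots of $D_q(\bar z,\cdot)$
are the reflections in the unit circle of those of $D_q(z,\cdot)$. No root is
unimodular if $z$ is nonreal. Finally, for $z=iy$, $y\to+\infty$, there are
$m_\pm$ roots of the form
\begin{equation}\label{1.3}
e^{\mp y}(1+O(1/y)).
\end{equation}

In Section \ref{s3} we prove that these three properties characterize Floquet
determinants (Theorem \ref{t3.1}). No smoothness or irreducibility of the
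curve $D=0$ is assumed, and no asymptotic condition is imposed along the real
axis. The corresponding result for matrix Hill operators is Theorem
\ref{t3.4}. We construct the monodromy matrix from the Hardy space of the
half $X=\{|w|<1\}$ of the curve. The idea of such a functional model is taken
from Sodin and Yuditskii \cite{SY97}, who work on plane domains. The Dirac
form of the resulting system comes from the fact that the functions
$e^{\pm iz}w$ are bounded on $X$.

In Section \ref{s4} we call $q$ \emph{regular} if the curve $D_q=0$ has no
singular points with $|w|<1$ and each of the matrices
\begin{equation}\label{1.4}
K_+=\int_0^1 qq^*\,dx, \quad K_-=\int_0^1 q^*q\,dx
\end{equation}
has simple eigenvalues. Regular potentials form a dense $G_\delta$ in
$\calQ$, and all scalar potentials are regular. For regular $q$ we show that
$\calI(q)/\calG$ is homeomorphic to the torus of unitary characters of
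$H_1(X,\bbZ)$ (Theorem \ref{t4.6}). The defocusing matrix nonlinear
Schr\"odinger equation
\begin{equation}\label{1.5}
iq_t=-q_{xx}+2qq^*q,
\end{equation}
which includes the Manakov system, becomes a linear flow on this torus
(Corollary \ref{c4.7}). We do not describe the isospectral sets of nonregular
potentials.

\section{Weyl--Titchmarsh Matrices and Floquet Multipliers}\label{s2}

We write $\bbC_\pm$ for the open upper and lower half-planes, $\bbT$ for the
unit circle, and $|\cdot|$ for Euclidean and operator norms. The norm in
$\calQ$ is given by $\|q\|^2=\int_0^1\tr(qq^*)\,dx$. The blocks of an
$n\times n$ matrix $M$ are denoted by $M_{++}$, $M_{+-}$, $M_{-+}$, $M_{--}$.
Scalar products are linear in the first argument, and $[u,v]=v^*ju$ on
$\bbC^n$. The letter $C$ without subscript denotes varying positive constants.

For every locally square integrable $q$, periodic or not, the Volterra
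equation for $Y$ yields the following standard relations, in which
$T=Y(1,\cdot)$:
\begin{gather}
Y(x,\zeta)^*jY(x,z)=j+i(z-\bar\zeta)\int_0^x Y(t,\zeta)^*Y(t,z)\,dt,
\label{2.1}\\
|Y(x,z)^{\pm1}|\le Ce^{|\Im z|} \ \ (0\le x\le1), \qquad
T(\lambda)-e^{i\lambda j}\to0 \ \ (\lambda\to\pm\infty), \label{2.2}\\
e^{-y}T(iy)\to\diag(0,I), \quad e^{-y}T(iy)^{-1}\to\diag(I,0)
\quad (y\to+\infty). \label{2.3}
\end{gather}
Moreover, weak convergence of potentials implies locally uniform convergence
of $Y$.

For $z\in\bbC_+$, the initial values of the solutions in $L^2(0,\infty)$ form
the graph $\{(a,s(z)a)\,|\,a\in\bbC^{m_+}\}$ of the Weyl--Titchmarsh matrix
$s(z)$. It is holomorphic and contractive. Since $T(z)$ maps this graph onto
the graph of another contraction, \eqref{2.3} shows that $s(iy)\to0$ as
$y\to+\infty$. For periodic $q$, the graph is the spectral subspace of
$T_q(z)$ associated with the open unit disk. We use the following part of
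A.~Sakhnovich's solution of the half-line inverse problem.

\begin{theorem}[\cite{Sa15}, \cite{Sa18}]\label{t2.1}
A locally square integrable potential on $[0,\infty)$ is uniquely determined
by its Weyl--Titchmarsh matrix. Every holomorphic contractive
$m_-\times m_+$ matrix function on $\bbC_+$ with entries in the Hardy space
$H^2(\bbC_+)$ is the Weyl--Titchmarsh matrix of such a potential.
\end{theorem}

In particular, $T_q$ determines $q\in\calQ$. We also recall a consequence of
M.~G.~Krein's theorem \cite[Lecture 16]{Le96}: an entire function which is a
quotient of bounded holomorphic functions in each of $\bbC_\pm$, and is
bounded on the imaginary axis, has exponential type zero and is therefore
constant.

\begin{hypothesis}\label{h2.2}
Let $m_\pm\ge0$ be integers with $n=m_++m_-\ge1$. Let $D(z,w)$ be a monic
polynomial in $w$ of degree $n$ whose coefficients are entire in $z$. Counting
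roots with multiplicity, assume the following: \\
$(i)$ The roots $w_1,\dots,w_n$ of $D(z,\cdot)$ are nonzero, and those of
$D(\bar z,\cdot)$ are $1/\bar w_1,\dots,1/\bar w_n$. \\
$(ii)$ $D(z,w)\ne0$ for $z\in\bbC\backslash\bbR$ and $w\in\bbT$. \\
$(iii)$ As $y\to+\infty$, $D(iy,\cdot)$ has $m_+$ roots $e^{-y}(1+O(1/y))$
and $m_-$ roots $e^{y}(1+O(1/y))$.
\end{hypothesis}

We allow $m_+m_-=0$ because this case occurs for factors of $D$. Then $Q=0$
in \eqref{1.1}.

\begin{lemma}\label{l2.3}
Let $q\in\calQ$. For large $y>0$ and $0\le x\le1$,
\begin{equation}\label{2.4}
Y(x,iy)=S(x)\diag\big(e^{-yx}C_+(x),e^{yx}C_-(x)\big)S(0)^{-1},
\end{equation}
where $S$ is $1$-periodic and, uniformly in $x$,
\begin{equation}\label{2.5}
S=I+O(y^{-1/2}), \quad C_\pm=I+O(1/y), \quad
C_\pm(1)=I\mp\frac{K_\pm}{2y}+o(1/y).
\end{equation}
The function $D_q$ satisfies Hypothesis \ref{h2.2} and determines the
eigenvalues of $K_\pm$. The set $\calI(q)$ is compact in $\calQ$.
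\end{lemma}
\begin{proof}
For large $y$, the contraction principle gives unique continuous periodic
solutions with $|s_\pm|\le1$ of the integrated Riccati equations
\begin{equation}\label{2.6}
\begin{split}
s_+(x)&=-\int_0^\infty e^{-2yt}(q^*-s_+qs_+)(x+t)\,dt,\\
s_-(x)&=\int_0^\infty e^{-2yt}(q-s_-q^*s_-)(x-t)\,dt.
\end{split}
\end{equation}
These equations show that
\begin{equation}\label{2.7}
s_\pm=O(y^{-1/2}) \text{ uniformly}, \qquad
2ys_+\to-q^*, \ \ 2ys_-\to q \ \text{ in } L^2(0,1).
\end{equation}
Now \eqref{2.4} and \eqref{2.5} hold with
$S=\left(\begin{smallmatrix}I&s_-\\s_+&I\end{smallmatrix}\right)$,
$C_+'=qs_+C_+$, $C_-'=q^*s_-C_-$, and $C_\pm(0)=I$. This proves condition
$(iii)$ and the claim about $K_\pm$. Condition $(i)$ follows from \eqref{2.1}
with $\zeta=\bar z$. If $T_q(z)\xi=w\xi$, then
$(1-|w|^2)[\xi,\xi]=2\Im z\int_0^1|Y\xi|^2dx$, which gives $(ii)$. Finally,
$\calI(q)$ is closed under weak limits, and the norm $(\tr K_+)^{1/2}$ is
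constant on it. Hence it is compact.
\end{proof}

Next we introduce the Riemann surface. Assume Hypothesis \ref{h2.2}, and call
$D$ \emph{reduced} if $D(z,\cdot)$ has $n$ distinct roots for some $z$. In
this case let $\Omega$ be the set of all nonreal $z$ with this property. It is
obtained from $\bbC\backslash\bbR$ by removing a discrete subset of $\bbC$.
Let $\Sigma$ be the normalization of the curve $D=0$. It is a possibly
disconnected Riemann surface on which $z$ and $w$ are holomorphic functions,
and $z:\Sigma\to\bbC$ is proper of degree $n$. By $(iii)$, $w$ is nonconstant
on each component. By $(i)$, the map $(z,w)\mapsto(\bar z,1/\bar w)$ lifts to
an antiholomorphic involution $\sigma$ of $\Sigma$. We set
\begin{equation}\label{2.8}
X=\{p\in\Sigma\,|\,|w(p)|<1\}, \quad
\partial X=\{p\in\Sigma\,|\,|w(p)|=1\}, \quad
\overline X=X\cup\partial X.
\end{equation}
By $(ii)$, $z$ is real on $\partial X$. Thus $\partial X$, which has no
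isolated points, is the fixed point set of $\sigma$ and hence a real analytic
curve. The part of $X$ over $\bbC_\pm$ is a branched covering with $m_\pm$
sheets.

\begin{lemma}\label{l2.4}
Assume Hypothesis \ref{h2.2} with $D$ reduced. Then
\begin{equation}\label{2.9}
|w|\le e^{-|\Im z|} \, \text{ on } \overline X.
\end{equation}
A bounded continuous function on $\overline X$ which is subharmonic in $X$
and nonpositive on $\partial X$ is nonpositive.
\end{lemma}
\begin{proof}
For $z\in\bbC_\pm$ let $f_k(z)$ be the sum of the $k$th powers of the roots
in the unit disk. It is holomorphic, bounded by $n$, and $O(e^{-k|z|})$ on the
imaginary axis. By the Phragm\'en--Lindel\"of principle,
$|f_k(z)|\le ne^{-k|\Im z|}$. Since $\limsup_k|f_k(z)|^{1/k}$ is the largest
modulus of these roots, \eqref{2.9} follows. Consequently,
$\phi=\ln|wz^{-1}\sin z|$ is subharmonic and nonpositive, and
$\phi\to-\infty$ as $|z|\to\infty$. For $u$ as in the second claim, apply the
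maximum principle to $u+\varepsilon\phi$ and let $\varepsilon\downarrow0$.
\end{proof}

It follows that $u(p)=\int_{\partial X}u\,d\omega_p$ for every bounded
harmonic $u$ which is continuous on $\overline X$, where $\omega_p$ denotes
harmonic measure.

\section{Characterization of Floquet Determinants for Dirac-Type and
Schr\"odinger Operators}\label{s3}

The principal result of this section is the converse of Lemma \ref{l2.3}.

\begin{theorem}\label{t3.1}
A function $D$ is the Floquet determinant of a potential $q\in\calQ$ if and
only if it satisfies Hypothesis \ref{h2.2}.
\end{theorem}

We first construct a matrix function with characteristic polynomial $D$, and
then identify it as a monodromy matrix.

\begin{lemma}\label{l3.2}
Assume Hypothesis \ref{h2.2} with $D$ reduced. There exist an $n$-dimensional
space $\calV$ with a nondegenerate Hermitian form $[\cdot,\cdot]$ and an
entire function $T$, with values in the operators on $\calV$, such that
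$\det(w-T(z))=D(z,w)$ and the following hold. \\
$(i)$ For $t\in\{-1,0,1\}$ put $T_t(z)=e^{itz}T(z)$. There are linear maps
$Y_t(\zeta)$ from $\calV$ to a Hilbert space such that
\begin{equation}\label{3.1}
[T_t(\zeta)u,T_t(\eta)v]=[u,v]+i(\zeta-\bar\eta)
\langle Y_t(\zeta)u,Y_t(\eta)v\rangle, \quad \zeta,\eta\in\Omega.
\end{equation}
$(ii)$ For $\zeta\in\Omega$, let $L_0(\zeta)$ and $L_1(\zeta)$ be the
spectral subspaces of $T(\zeta)$ for $|w|<1$ and $|w|>1$, respectively. The
form $(\Im\zeta)[\cdot,\cdot]$ is positive definite on $L_0(\zeta)$ and
negative definite on $L_1(\zeta)$, and $L_k(\bar\zeta)=L_k(\zeta)^{[\perp]}$
for $k=0,1$.
\end{lemma}
\begin{proof}
\emph{The Hardy space.} Let $\omega$ be the sum of the harmonic measures
$\omega_p$ over the points $p\in X$ with $z(p)=\pm i$. Every component of $X$
contains such a point. In $\calH=L^2(\partial X,\omega)$, multiplication by
$z$ is a self-adjoint operator $Z$, and multiplication by $w$ is a unitary
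operator $W$. Put $R_\zeta=(Z-\zeta)^{-1}$. Let $\calA$ be the algebra of
bounded continuous functions on $\overline X$ which are holomorphic in $X$.
Let $\calH_0$ be its closure in $\calH$, let $\calH_1=\calH_0^\perp$, and let
$P_0,P_1$ be the corresponding orthogonal projections. By Harnack's
inequality, evaluation at a point of $X$ extends to a bounded functional on
$\calH_0$. By \eqref{2.9}, $e^{itz}w\in\calA$ for $|t|\le1$.

For $\zeta\in\Omega$ and $h\in\calH_0$ we claim that
\begin{equation}\label{3.2}
R_\zeta h\in\calH_0 \ \text{ if and only if } \ h(p)=0
\text{ for all $p\in X$ with $z(p)=\zeta$}.
\end{equation}
Polynomials in $w$ take arbitrary values on this fiber. Hence, if $h$ vanishes
on the fiber, it is a limit of functions $f\in\calA$ which vanish there, and
for these $f/(z-\zeta)\in\calA$. Conversely, let $R_\zeta h\in\calH_0$. The
function $\phi=w(e^{iz}-e^{i\zeta})/(z-\zeta)$ lies in $\calA$ and has no
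zeros on the fiber. Since $\phi h=w(e^{iz}-e^{i\zeta})R_\zeta h$, the function
$h$ vanishes there. This proves \eqref{3.2}. In particular, $P_1R_\zeta P_0$
has rank $m_\pm$ for $\zeta\in\Omega\cap\bbC_\pm$.

\emph{The space of boundary values.} On $\dom(Z)$ define the Hermitian form
\begin{equation}\label{3.3}
[f,g]=i\langle P_0Zf,g\rangle-i\langle P_0f,Zg\rangle
=-i\langle P_1Zf,g\rangle+i\langle P_1f,Zg\rangle.
\end{equation}
Let $\calV$ be the quotient of $\dom(Z)$ by the kernel of this form, and let
$\Gamma$ be the quotient map. For $h,h'\in\calH$ one computes
\begin{equation}\label{3.4}
[R_\zeta h,R_{\bar\zeta}h']
=i\langle(P_1R_\zeta P_0-P_0R_\zeta P_1)h,h'\rangle.
\end{equation}
Thus $\Gamma R_\zeta h=0$ precisely when $P_1R_\zeta P_0h=0$ and
$P_0R_\zeta P_1h=0$. Hence $\calV$ is the direct sum of the spaces
$L_k(\zeta)=\Gamma R_\zeta\calH_k$, $k=0,1$, and $\dim\calV=n$. The map
$\Gamma$ is continuous in the graph norm of $Z$, since its kernel is closed.
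By \eqref{3.4} and a count of dimensions,
$L_k(\bar\zeta)=L_k(\zeta)^{[\perp]}$. By \eqref{3.3},
$[f,f]=2\Im\zeta\,\|P_1f\|^2$ for $f\in R_\zeta\calH_0$, and
$[f,f]=-2\Im\zeta\,\|P_0f\|^2$ for $f\in R_\zeta\calH_1$. So the spaces
$L_k(\zeta)$ have the properties listed in $(ii)$.

\emph{The transfer matrix.} By \eqref{3.2}, $L_0(\zeta)$ can be identified
with the space of functions on the fiber of $X$ over $\zeta$. Let
$\Lambda(\zeta)$ be multiplication by $w$ on this space. The form
$[\cdot,\cdot]$ puts $L_1(\zeta)$ and $L_0(\bar\zeta)$ in duality. Let
$\Lambda(\bar\zeta)^\dagger$ be the operator on $L_1(\zeta)$ adjoint to
$\Lambda(\bar\zeta)$, and set
\[
T(\zeta)=\Lambda(\zeta)\oplus(\Lambda(\bar\zeta)^\dagger)^{-1}, \quad
\zeta\in\Omega.
\]
By Hypothesis \ref{h2.2}\,$(i)$, its characteristic polynomial is
$D(\zeta,\cdot)$, and the $L_k(\zeta)$ are its spectral subspaces.

Fix $t$ and put $U=e^{itZ}W$. This unitary operator commutes with $Z$, and
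$U\calH_0\subseteq\calH_0$, $U^*\calH_1\subseteq\calH_1$. For
$h_k\in\calH_k$, \eqref{3.2} and \eqref{3.4} give
\[
\Gamma R_\zeta Uh_0=e^{it\zeta}\Lambda(\zeta)\Gamma R_\zeta h_0, \quad
\Gamma R_\zeta U^*h_1=e^{-it\zeta}\Lambda(\bar\zeta)^\dagger
\Gamma R_\zeta h_1.
\]
Let $\calK_t=U^*\calH_0\ominus\calH_0$, so that
$\calK_t^\perp=\calH_0\oplus U^*\calH_1$. It follows that
\begin{equation}\label{3.5}
\Gamma Uf=T_t(\zeta)\Gamma f \ \text{ whenever } \
(Z-\zeta)f\perp\calK_t,
\end{equation}
and that every $u\in\calV$ equals $\Gamma f$ for some such $f$. Choose $f$
linearly in $u$ and put $Y_t(\zeta)u=P_{\calK_t}f$. Then \eqref{3.1} follows
from \eqref{3.3}, because $U^*P_0U=P_0+P_{\calK_t}$.

\emph{Analytic continuation.} Take $t=0$. For $g\in\calK_0$ set
$v_k=\Gamma W^kR_\zeta g$ and $B(\zeta)g=v_1-T(\zeta)v_0$. For $k\ne0$ we have
$W^kg\perp\calK_0$, and hence $v_{k+1}=T(\zeta)v_k$ by \eqref{3.5}. Since $D$
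is monic, the Cayley--Hamilton theorem yields
\[
\Gamma W^{1-n}D(\zeta,W)R_\zeta g
=D(\zeta,T(\zeta))v_{1-n}+B(\zeta)g=B(\zeta)g.
\]
On $\partial X$ we have $D(z,w)=0$. Therefore
$(1+|z|)D(\zeta,w)/(z-\zeta)$ is entire in $\zeta$ and is bounded on
$\partial X$, locally uniformly in $\zeta\in\bbC$. Thus $B$ extends to an
entire operator function. By \eqref{3.5}, every $f\in\dom(Z)$ satisfies
\[
T(\zeta)\Gamma f=\Gamma Wf-B(\zeta)P_{\calK_0}(Z-\zeta)f.
\]
Hence $T$ extends to an entire function as well.
\end{proof}

\begin{lemma}\label{l3.3}
In the situation of Lemma \ref{l3.2}, the spaces $L_0(\pm iy)$ converge as
$y\to+\infty$ to a positive definite subspace $E_+$ and to
$E_-=E_+^{[\perp]}$, respectively. With respect to any orthonormal bases of
$E_+$ and $E_-$, one has $T=T_q$ for some $q\in\calQ$.
\end{lemma}
\begin{proof}
\emph{Asymptotics.} We consider only large $y$ with $iy\in\Omega$. The
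resulting estimates for $T$ extend to all large $y$ by continuity. Give each
definite subspace the norm $|[u,u]|^{1/2}$. By \eqref{3.1} with $t=\pm1$, the
operators
\begin{equation}\label{3.6}
e^yT(\pm iy)|_{L_0(\pm iy)} \quad\text{and}\quad
e^yT(\pm iy)^{-1}|_{L_1(\pm iy)}
\end{equation}
are contractions. Their eigenvalues are $1+O(1/y)$. Any such contraction $A$
satisfies
\begin{equation}\label{3.7}
I-A^*A=O(1/y), \quad A=I+O(y^{-1/2}),
\end{equation}
as one sees from its determinant and its triangular form.

For maximal positive definite subspaces $F,F'$ of $\calV$, let
$\sinh d(F,F')$ be the maximum of $|[u,v]|$ over unit vectors $u\in F$ and
$v\in F'^{[\perp]}$. Equivalently, $\tanh d(F,F')$ is the norm of the
contraction from $F'$ to $F'^{[\perp]}$ whose graph is $F$. Thus $d$ is the
Carath\'eodory metric of the matrix ball, which is complete.

We apply \eqref{3.1} with $t=-1$, $\eta=-iy'$, and a unit vector
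$v\in L_0(-iy')$ in two cases. In the first, $\zeta=iy$, $y\le y'\le3y$, and
$u$ is a unit vector in $F=L_0(iy)$. In the second, $\zeta=-iy$, $y'=y$, and
$u$ is a unit vector in $F=L_1(-iy)$. In both cases, \eqref{3.7} and the
diagonal case of \eqref{3.1} give
\[
\|Y_{-1}(\zeta)u\|^2\le Cy^{-2}, \quad \|Y_{-1}(\eta)v\|^2\le Cy^{-1}.
\]
Also, $T_{-1}(\zeta)u\in F$ has norm at most $2$, and
$T_{-1}(\eta)v\in L_0(-iy')$ has norm at most $e^{-2y}$. Therefore
\[
\sinh d(F,L_0(iy'))\le 2e^{-2y}\sinh d(F,L_0(iy'))+Cy^{-1/2}.
\]
Sum the first case along a sequence with $2\le y_{k+1}/y_k\le3$. This shows
that $L_0(iy)$ converges to a maximal positive definite subspace $E_+$. Both
$L_0(iy)$ and $L_1(-iy)$ lie within $O(y^{-1/2})$ of $E_+$.

Choose orthonormal bases of $E_\pm$, so that $\calV=\bbC^n$ and
$[u,v]=v^*ju$. Since $L_1(iy)=L_1(-iy)^{[\perp]}$, we obtain
\[
T(iy)=\begin{pmatrix}I&s_-\\s_+&I\end{pmatrix}
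\begin{pmatrix}e^{-y}C_+&0\\0&e^yC_-\end{pmatrix}
\begin{pmatrix}I&s_-\\s_+&I\end{pmatrix}^{-1},
\]
where $s_\pm=O(y^{-1/2})$, $C_\pm\to I$ by \eqref{3.7}, and
$\det C_\pm=1+O(1/y)$. Hence $T$ satisfies \eqref{2.3}. Moreover,
$e^{-y}T_{--}(iy)=C_-(I-s_+s_-)^{-1}+O(e^{-2y})$, so that
\begin{equation}\label{3.8}
\det(e^{-y}T_{--}(iy))=1+O(1/y).
\end{equation}

\emph{The reflection coefficient.} By \eqref{3.1}, $T_t^*jT_t\le j$ in
$\bbC_+$, and hence also $T_tjT_t^*\le j$. So $T_{--}$ is invertible there,
and
\begin{equation}\label{3.9}
T=\begin{pmatrix}I&r'\\0&I\end{pmatrix}
\begin{pmatrix}t_+&0\\0&t_-^{-1}\end{pmatrix}
\begin{pmatrix}I&0\\r&I\end{pmatrix},
\end{equation}
where $t_-^{-1}=T_{--}$ and $t_+^{-1}=(T^{-1})_{++}$. The functions
$r,r',t_\pm$ are, up to sign, the blocks of the Potapov--Ginzburg transform of
$T$, and so they are holomorphic contractions. By \eqref{2.3},
\begin{equation}\label{3.10}
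r'(iy)\to0, \quad e^yt_\pm(iy)\to I.
\end{equation}
Put $\tau=e^{-iz}t_-$. The lower right block of $T_1jT_1^*\le j$ gives
$rr^*+\tau\tau^*\le I$. Thus $\tr(rr^*)\le h$, where $h=-2\ln|\det\tau|$ is
nonnegative and harmonic. By \eqref{3.8}, $h(iy)=O(1/y)$. The Poisson
representation of $h$ now shows that
\[
\int_\bbR h(\lambda+i\varepsilon)\,d\lambda
\le\liminf_{y\to\infty}\pi y\,h(iy+i\varepsilon)\le C, \quad \varepsilon>0.
\]
Hence $r$ has entries in $H^2(\bbC_+)$. By Theorem \ref{t2.1}, $-r$ is the
Weyl--Titchmarsh matrix of a locally square integrable $q$ on $[0,\infty)$.

\emph{Identification.} Let $\hatt T=Y(1,\cdot)$ for this $q$. It also
satisfies \eqref{3.9} and \eqref{3.10}, with entries marked by hats. Put
$N=\hatt t_-^{-1}(\hatt r-r)\hatt t_+^{-1}$. The matrix $\hatt T$ maps the
graph of $-r$ onto the graph of the Weyl--Titchmarsh matrix $s_1$ of
$q(\cdot+1)$. By \eqref{3.9}, this means that $N=s_1(I+\hatt r'N)$, and so
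$N(iy)\to0$. Consequently,
\[
T\hatt T^{-1}=\begin{pmatrix}I&r'\\0&I\end{pmatrix}
\begin{pmatrix}t_+\hatt t_+^{-1}&0\\-t_-^{-1}\hatt t_-N&t_-^{-1}\hatt t_-
\end{pmatrix}\begin{pmatrix}I&-\hatt r'\\0&I\end{pmatrix}
\]
tends to $I$ along the positive imaginary axis. The entries of the entire
function $M=T\hatt T^{-1}$ are quotients of bounded functions in $\bbC_+$.
Since $M(\bar z)^*jM(z)=j$, the corresponding statements hold in $\bbC_-$.
By Krein's theorem, $M=I$. It remains to extend $q|_{[0,1]}$ periodically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.1}]
Necessity is contained in Lemma \ref{l2.3}. For sufficiency, write
$D=D_1D_2\cdots$, where for $z$ outside a discrete set $D_k(z,\cdot)$ is the
monic polynomial whose roots, all simple, are the roots of $D(z,\cdot)$ of
multiplicity at least $k$. Its coefficients are locally bounded and hence
entire. Each nonconstant $D_k$ is reduced and satisfies Hypothesis \ref{h2.2}
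with some integers $m_\pm^{(k)}$, and these add up to $m_\pm$. Lemmas
\ref{l3.2} and \ref{l3.3} provide a potential for each $D_k$. The direct sum
of these systems has Floquet determinant $D$.
\end{proof}

We turn to the matrix Hill equation $-u''+Vu=\lambda u$. Its Floquet
determinant is again the characteristic polynomial of the monodromy matrix.

\begin{theorem}\label{t3.4}
Let $\Delta(\lambda,w)$ be a monic polynomial in $w$ of degree $2m$ with
entire coefficients. It is the Floquet determinant of a Hill equation with
$V=V^*\in L^2(\bbR/\bbZ)^{m\times m}$ if and only if it satisfies conditions
$(i)$ and $(ii)$ of Hypothesis \ref{h2.2} and, as $y\to+\infty$, the
polynomial $\Delta(-y^2,\cdot)$ has $m$ roots $w_1,\dots,w_m$ with
\begin{equation}\label{3.11}
w_k=e^{-y}(1+O(1/y)), \quad
\sum_{k=1}^m\ln|w_k|=-my-\frac ay+O(y^{-3})
\end{equation}
for some $a\in\bbR$.
\end{theorem}
\begin{proof}
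For a Hill equation, $(i)$ and $(ii)$ follow from self-adjointness. As in
\eqref{2.6}, for large $y$ the equation
\begin{equation}\label{3.12}
-\rho'+2y\rho+\rho^2=V
\end{equation}
has a periodic Hermitian solution with $\|\rho\|=O(1/y)$. The solutions of
$u'=-(y+\rho)u$ solve the Hill equation at $\lambda=-y^2$, and their
multipliers are $w_k=e^{-y}(1+O(1/y))$. Liouville's formula and \eqref{3.12}
give
\begin{equation}\label{3.13}
-2y\bigg(my+\sum_{k=1}^m\ln|w_k|\bigg)=\int_0^1\tr V\,dx-\|\rho\|^2.
\end{equation}
This proves necessity.

For sufficiency, a real shift of $\lambda$ preserves the form of \eqref{3.11}
and allows us to assume that there are no unimodular roots for $\lambda<0$.
Then $D(z,w)=\Delta(z^2,w)$ satisfies Hypothesis \ref{h2.2} with $m_\pm=m$,
and its factors $D_k$ are even in $z$. For each factor, the map
$(z,w)\mapsto(-z,w)$ induces a unitary involution of $\calH$ which commutes
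with $P_0$ and $W$ and anticommutes with $Z$. It descends to an involution
$\iota$ of $\calV$ with
\[
[\iota u,\iota v]=-[u,v], \quad \iota T(-z)\iota=T(z), \quad \iota E_+=E_-.
\]
Choose the bases in Lemma \ref{l3.3} so that
$\iota=\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$. Then
$T_{q^*}(z)=\iota T_q(-z)\iota=T_q(z)$, and so $q=q^*$. Taking the direct sum,
we obtain $D=D_q$ with $q=q^*$.

The sum $u$ of the two components of a solution of \eqref{1.1} satisfies
$-u''+Vu=z^2u$ with the distribution $V=q'+q^2$. For $z\ne0$ the two monodromy
matrices are similar. It remains to prove that $V\in L^2$. With $s_+=s_+^*$
from \eqref{2.6}, the Hermitian function
\[
\rho=-q-2ys_+(I+s_+)^{-1}
\]
satisfies \eqref{3.12} in the sense of distributions. It also satisfies
\eqref{3.13}, with $\|q\|^2$ in place of $\int_0^1\tr V\,dx$. By \eqref{3.11},
$\|\rho\|^2$ is a constant plus $O(y^{-2})$. By \eqref{2.7}, $\|\rho\|\to0$,
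so the constant is zero. Thus $2y\rho$ is bounded in $L^2$. Since
$2y\rho=V+\rho'-\rho^2\to V$ as distributions, $V\in L^2$.
\end{proof}

\begin{remark}\label{r3.5}
For finite difference systems the curve is algebraic and Lemma \ref{l3.3} is
not needed (cf.\ \cite{MM79}, \cite{SY97}, \cite{Vi93}). Let $D$ be reduced of
degree $2m$, let it satisfy $(i)$ and $(ii)$, and suppose that $m$ roots are
of exact order $|z|^{-\ell}$ as $|z|\to\infty$, where $\ell\in\bbN$. For
$k\in\bbZ$, let $\calH^k$ be the closure in $\calH$ of the functions which are
continuous on $\overline X$, holomorphic in $X$, and $O(|z|^{-k})$ at
infinity. Then $\calH^k\ominus\calH^{k+1}$ has dimension $m$,
$Z\calH^{k+1}\subseteq\calH^k$, and $W\calH^k=\calH^{k+\ell}$. So $Z$ is itself
an $\ell$-periodic block Jacobi matrix. Its Floquet determinant vanishes on
$\partial X$ and hence equals $D$.
\end{remark}

\section{Isospectral Sets and the Matrix Nonlinear Schr\"odinger
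Equation}\label{s4}

In this section $m_\pm\ge1$, and $D_z$, $D_w$ denote the partial derivatives
of $D=D_q$.

\begin{definition}\label{d4.1}
A potential $q\in\calQ$ is \emph{regular} if each of the matrices $K_\pm$ in
\eqref{1.4} has simple eigenvalues and $D$, $D_z$, $D_w$ have no common zero
with $|w|<1$.
\end{definition}

By Lemma \ref{l2.3}, regularity depends only on $D$, and the first condition
implies that $D$ is reduced. If $m_\pm=1$, multiple roots can only be $\pm1$,
so every potential is regular.

\begin{lemma}\label{l4.2}
The regular potentials form a dense $G_\delta$ in $\calQ$.
\end{lemma}
\begin{proof}
Let $\calQ_0$ be the set of $q$ for which $K_\pm$ have simple eigenvalues and
every constant block diagonal matrix commuting with $Q(x)$ for a.e.\ $x$ is
scalar. It is defined by the nonvanishing of continuous real polynomials in
$q$. It is nonempty, as one sees by taking the entries of $q$ to be orthogonal
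functions with generic norms. Hence $\calQ_0$ is open and dense. Fix a compact
set $\mathcal C\subset\{(z,w)\,|\,|w|<1\}$. Having no singular point in
$\mathcal C$ is an open condition on $q$. By Baire's theorem, it suffices to
show that it is dense in $\calQ_0$.

Let $q\in\calQ_0$, and let $(z_0,w_0)$ be one of the finitely many singular
points in $\mathcal C$. Let the columns of $\Xi$ and the rows of $\wti\Xi$ be
bases of the right and left kernels of $w_0-T_q(z_0)$. Their number $k$ is
less than $n$, since not all multipliers lie in the open unit disk. As
$\delta q$ ranges over $\calQ$, the matrices
\begin{equation}\label{4.1}
\wti\Xi\,\delta T\,\Xi=w_0\int_0^1\wti\Xi Y^{-1}\delta Q\,Y\Xi\,dx
\end{equation}
span $\bbC^{k\times k}$ over $\bbC$. Otherwise $N=Y\Xi A\wti\Xi Y^{-1}$ would
be block diagonal for all $x$, for some $A\ne0$. Then $N'=QN-NQ$, where the
left side is block diagonal and the right side is off-diagonal. So $N$ would
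be a nonzero scalar, although its rank is at most $k$.

Choose $\delta q_1,\dots,\delta q_r$ for which the matrices \eqref{4.1} span
at each of the singular points, and consider $Q+\sum t_l\,\delta Q_l$ with
$t\in\bbC^r$. Near $(z_0,w_0,0)$, taking a Schur complement shows that $D$ is
a unit times $\det A(z,w,t)$, where $A$ is a holomorphic $k\times k$ matrix
function. By \eqref{4.1}, $A$ is a submersion. The set where $A$ has corank at
least two is thus a finite union of manifolds of dimension at most $r-2$. The
set where it has corank one is a manifold, on which the singular points of the
curves are the critical points of the projection to $t$. By Sard's theorem,
the parameters $t$ with a singular point near $(z_0,w_0)$ form a null set in
$\bbC^r$. Since the singular point at $t=0$ is isolated, they also form an
analytic set near $0$, by the finite mapping theorem. Hence this set is
nowhere dense in $\bbR^r$, which proves the claim.
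\end{proof}

From now on $D$ is the Floquet determinant of a regular potential, $\calI$ is
its isospectral set, and $q\in\calI$. Let
\[
\calE=\{\lambda\in\bbR\,|\,|\lambda|\ge\lambda_0,\ |\sin\lambda|\ge1/2\}.
\]
If $\lambda_0$ is large and $\lambda\in\calE$, then by \eqref{2.2} the
spectral subspaces of $T_q(\lambda)$ for the eigenvalues near
$e^{\pm i\lambda}$ are close to the eigenspaces of $j$. They are therefore
uniformly definite. Since $T_q(\lambda)$ preserves $[\cdot,\cdot]$, all points
of $\Sigma$ over $\calE$ lie on $\partial X$.

We call a function $U\ge0$ \emph{negligible} if
$R^{-2}\int_R^{2R}U(\pm iy)\,dy\to0$ as $R\to\infty$. A nonnegative
superharmonic function on a half-plane is the sum of a linear term
$a|\Im z|$, a Poisson integral, and a Green potential. The last two are
negligible by dominated convergence. The following Phragm\'en--Lindel\"of
principle is of a familiar type (cf.\ \cite{Be80}).

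\begin{lemma}\label{l4.3}
Let $U\ge0$ be continuous and subharmonic on $\bbC$. Suppose that $U$ is
negligible, vanishes on $\calE$, and has a superharmonic majorant in each of
$\bbC_\pm$. Then $U=0$.
\end{lemma}
\begin{proof}
In each half-plane, the least harmonic majorant $H$ of $U$ differs from $U$ by
a Green potential. So $H$ has no linear term and is the Poisson integral of
$U|_\bbR$. In particular, $H(\bar z)=H(z)$. Choose $R$ so that every interval
of length $R$ contains a unit subinterval of $\calE$. For $x\in\bbR$, let $h$
be harmonic in $|z-x|<R$ with boundary values $U$. The function $h-U\ge0$ is
superharmonic. By Harnack's inequality, it is at least $h(x)/3$ on a unit
interval within distance $R/2$ of $x$. Hence $h(x)-U(x)\ge ch(x)$ with $c>0$
independent of $x$, and so
\[
U(x)\le\frac{1-c}{2\pi}\int_0^{2\pi}H(x+Re^{i\varphi})\,d\varphi.
\]
Integration against the Poisson kernel at $iy$ and Harnack's inequality give
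\[
H(iy)\le\frac{1-c}{\pi}\int_0^{\pi}H(iy+Re^{i\varphi})\,d\varphi
\le(1-c)(1+O(1/y))H(iy).
\]
Thus $H=0$.
\end{proof}

For a function $u$ on $X$, let $(\Tr u)(\zeta)$ be the sum of its values at
the points of $X$ over $\zeta$, counted with multiplicity. On $\bbC_\pm$ this
operation preserves subharmonicity and superharmonicity. Let $G$ be the
Green's function of $X$. By \eqref{2.2} and \eqref{2.9}, the functions
$w^ND_z$ and $w^ND_w$ are bounded on $X$ for large $N$. Neither vanishes
identically on a component. Hence the Green potential
\begin{equation}\label{4.2}
g=\sum_{p\in X,\ D_z(p)=0}G(\cdot,p),
\end{equation}
with zeros counted according to multiplicity, converges. The zeros are
discrete in $\Sigma$, so $g$ vanishes continuously on $\partial X$. Each
$\Tr G(\cdot,p)$ is bounded near infinity and so has no linear term in
$\bbC_\pm$. The same then holds for the sum, and $\Tr g$ is negligible. We
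will often use that a subharmonic function bounded above by a Green potential
is nonpositive.

The right and left kernels of $w-T_q(z)$ extend across the exceptional points
to holomorphic line bundles over $\Sigma$. Denote the first by $\ell_q$. For
local nonvanishing holomorphic sections $\xi$ and $\wti\xi$ of these bundles
put
\begin{gather*}
\psi=Y\xi, \quad \wti\psi=\wti\xi Y^{-1}j, \quad
\beta=\int_0^1\wti\psi\psi\,dx,\\
\|\xi\|_q^2=\int_0^1|w^{-x}\psi|^2dx, \quad
\|\wti\xi\|_q^2=\int_0^1|w^{x}\wti\psi|^2dx.
\end{gather*}
The logarithms of these norms are subharmonic. The Riesz measure $\mu_q$ of
$\ln\|\xi\|_q$ does not depend on the choice of $\xi$. Since
$\partial_zT_q=iT_q\int_0^1Y^{-1}jY\,dx$, we have
\begin{equation}\label{4.3}
\adj(w-T_q)=c\,\xi\wti\xi, \quad D_w=c\,\wti\xi\xi, \quad D_z=-icw\beta,
\quad \wti\xi\xi\,dw=iw\beta\,dz,
\end{equation}
where $c$ is holomorphic. By regularity, $c$ has no zeros in $X$, and
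$\wti\xi\xi$ and $\beta$ have no common zero in $X$. On $\partial X$, the row
$\wti\xi$ is a multiple of $\xi^*j$, and $\wti\psi$ is the same multiple of
$\psi^*$. Hence
\begin{equation}\label{4.4}
|\beta|=\|\xi\|_q\|\wti\xi\|_q, \quad
[\xi,\xi]\,dw=iw\|\xi\|_q^2\,dz \quad\text{on }\partial X.
\end{equation}
Let $\Pi_q=\xi\wti\xi/(\wti\xi\xi)$ be the eigenprojection. By \eqref{4.3} and
\eqref{4.4}, the differential $\Pi_q\,dz$ is holomorphic on $\overline X$.

Finally, consider the points of $X$ over $iy$ as $y\to+\infty$. By
\eqref{2.4}, \eqref{2.5}, and the simplicity of the eigenvalues of $K_+$, unit
vectors $\xi$ and $\wti\xi^*$ tend, up to phases, to the same vector $(a,0)$,
where $a$ is an eigenvector of $K_+$. Moreover, $w^{-x}\psi=\xi+o(1)$ and
$w^x\wti\psi=\wti\xi j+o(1)$. The points over $-iy$ are treated in the same
way with $K_-$. Thus, far out over the imaginary axis,
\begin{equation}\label{4.5}
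\|\xi\|_q\asymp|\xi|, \quad |\beta|\asymp\|\xi\|_q\|\wti\xi\|_q, \quad
|\Pi_q|\le C.
\end{equation}

The next lemma gives a bound which is the same for all $q\in\calI$.

\begin{lemma}\label{l4.4}
The Green potential $v_q$ of $\mu_q$ on $X$ satisfies $0\le v_q\le g$.
\end{lemma}
\begin{proof}
Put $\nu=\|\xi\|_q\|\wti\xi\|_q/|\beta|\ge1$ and $u=\ln\nu-g$. By \eqref{4.3},
the singularities cancel, and $u$ is a continuous subharmonic function on $X$
whose Riesz measure is at least $\mu_q$. By \eqref{4.4}, it vanishes
continuously on $\partial X$. So $u^+$, extended by zero, is subharmonic on
$\Sigma$. Hence $U=\Tr u^+$ is continuous and subharmonic on $\bbC$ and
vanishes on $\calE$. It is bounded on the imaginary axis by \eqref{4.5}. By
\eqref{2.2}, \eqref{2.9}, and \eqref{4.3},
\[
u^+\le\ln\nu\le C-\ln|w^ND_z|
\]
for large $N$, and the right side is superharmonic. Lemma \ref{l4.3} now gives
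$u\le0$. By the Riesz decomposition, $v_q\le-u\le g$.
\end{proof}

\begin{definition}\label{d4.5}
Give $\ell_q|_X$ the norm $e^{v_q}\|\xi\|_q$. Its logarithm is harmonic for
every nonvanishing holomorphic section $\xi$. So there are local holomorphic
sections of norm one, unique up to unimodular constants. We call them
\emph{unit sections}. Their monodromy is a character
\[
\alpha(q)\in\bbT(X)=\operatorname{Hom}(H_1(X,\bbZ),\bbT).
\]
\end{definition}

This is the analog of the generalized Abel map of \cite{SY97}. Since
$H_1(X,\bbZ)$ is free abelian, $\bbT(X)$ with the topology of pointwise
convergence is a product of at most countably many circles. By Lemma
\ref{l4.4}, a unit section satisfies
\begin{equation}\label{4.6}
e^{-g}\le\|\xi\|_q\le1.
\end{equation}
If $\xi_0$ is a frame of $\ell_q$ near a point of $\partial X$, the harmonic
function $v_q+\ln\|\xi_0\|_q$ has real analytic boundary values and so extends
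across $\partial X$. Therefore unit sections extend holomorphically across
$\partial X$, and $\|\xi\|_q=1$ there.

\begin{theorem}\label{t4.6}
Let $\calI$ be the isospectral set of a regular potential. Then $\alpha$
induces a homeomorphism of $\calI/\calG$ onto the torus $\bbT(X)$.
\end{theorem}
\begin{proof}
The map $\alpha$ is $\calG$-invariant and $\calI$ is compact. So it suffices
to show that the induced map is continuous and bijective.

\emph{Continuity.} Let $q_k\to q$ in $\calI$. Locally on $X$, a fixed column of
$\adj(w-T_{q_k})$ provides frames $\xi_k$ which converge to a frame of
$\ell_q$. By Lemma \ref{l4.4}, the harmonic functions
$v_{q_k}+\ln\|\xi_k\|_{q_k}$ form a normal family. If $v$ is a limit point of
$v_{q_k}$, then $v-v_q$ is harmonic on $X$ and $|v-v_q|\le g$. Hence $v=v_q$.
Thus the norms in Definition \ref{d4.5} converge, and
$\alpha(q_k)\to\alpha(q)$.

\emph{Injectivity.} Suppose $\alpha(q_1)=\alpha(q_2)$, and choose $\lambda_0$
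large enough for both potentials. There is a holomorphic isomorphism
$\theta:\ell_{q_1}\to\ell_{q_2}$ over $\overline X$ which maps unit sections
to unit sections. By \eqref{4.4}, it preserves $[\xi,\xi]$ on $\partial X$.
Hence the meromorphic matrix functions $F=\theta\Pi_{q_1}$ and
$\wti F=\theta^{-1}\Pi_{q_2}$ satisfy $F=j\wti F^*j$ on $\partial X$. Extend
$F$ to $\Sigma$ by setting $F(\sigma p)=j\wti F(p)^*j$ for $p\in X$. Then
$F\,dz$ is holomorphic on $\Sigma$, and therefore
\[
\Phi(\zeta)=\sum_{p\in\Sigma,\ z(p)=\zeta}F(p), \quad \zeta\in\Omega,
\]
extends to an entire function. It satisfies $\Phi T_{q_1}=T_{q_2}\Phi$.

Let $\lambda\in\calE$ be a point with distinct multipliers. The eigenvectors
of each $T_{q_k}(\lambda)$ are $[\cdot,\cdot]$-orthogonal, so $\Phi(\lambda)$
preserves $[\cdot,\cdot]$. It maps the two uniformly definite spectral
subspaces of $T_{q_1}(\lambda)$ onto those of $T_{q_2}(\lambda)$. Hence
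$|\Phi|\le C_0$ on $\calE$ for some constant $C_0$.

We apply Lemma \ref{l4.3} to $U=\ln^+(|\Phi|/C_0)$. By \eqref{2.2},
\eqref{2.9}, \eqref{4.3}, and \eqref{4.6}, both $\ln^+|F|$ and
$\ln^+|\wti F|$ are bounded on $X$ by the superharmonic function
$C+g-\ln|w^ND_w|$. This gives the required majorants. By \eqref{4.5} and
\eqref{4.6}, they are bounded by $C+g$ far out over the imaginary axis. So $U$
is negligible. Thus $U=0$, and $\Phi$ is constant.

By \eqref{2.3}, $\Phi$ commutes with $j$. Since it preserves $[\cdot,\cdot]$,
it has the form $\diag(u_+,u_-)$ with $u_\pm$ unitary. Then $u_+q_1u_-^*$ and
$q_2$ have the same monodromy matrix, and they coincide by Theorem \ref{t2.1}.

\emph{Darboux transformations.} Fix $p\in X$ with $z_0=z(p)\in\Omega$. Let
$\psi=(\psi_+,\psi_-)^\top$ be a Floquet solution at $p$. By \eqref{2.1},
$[\psi(x),\psi(x)]=2\Im z_0\int_x^\infty|\psi|^2dt\ne0$. Define the periodic
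functions
\begin{equation}\label{4.7}
\Pi=\frac{\psi\psi^*j}{[\psi,\psi]}, \quad
M(x,z)=I-\frac{z_0-\bar z_0}{z-\bar z_0}\,\Pi(x), \quad
q^p=q+4\Im z_0\,\frac{\psi_+\psi_-^*}{[\psi,\psi]}.
\end{equation}
This is the classical B\"acklund--Darboux transformation (see, e.g.,
\cite{SSR13}). The identities
\[
Q^p=Q+i(z_0-\bar z_0)(j\Pi-\Pi j), \quad
\Pi'=(i\bar z_0j+Q^p)\Pi-\Pi(i\bar z_0j+Q)
\]
show that $M$ maps solutions of \eqref{1.1} for $q$ to solutions for $q^p$.
Thus $T_{q^p}=M(0,\cdot)T_qM(0,\cdot)^{-1}$ and $q^p\in\calI$.

Let $\xi$ be a unit section for $q$, and consider the section
$\xi^p=M(0,z)\xi$ of $\ell_{q^p}$. It has no poles over $\bar z_0$, since by
\eqref{2.1} decaying solutions at $z_0$ and at $\bar z_0$ are
$[\cdot,\cdot]$-orthogonal. We have $M(\cdot,z_0)=I-\Pi$ and
$M^{-1}=I+(z_0-\bar z_0)(z-z_0)^{-1}\Pi$. Hence $\xi^p$ has a simple zero at
$p$ and no other zeros in $X$. For real $z$ the matrix $M$ preserves
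$[\cdot,\cdot]$, so $\|\xi^p\|_{q^p}=1$ on $\partial X$ by \eqref{4.4}.
Consequently,
\[
u=v_{q^p}+\ln\|\xi^p\|_{q^p}+G(\cdot,p)
\]
is harmonic on $X$ and vanishes on $\partial X$. Since $M^{\pm1}$ are bounded
for large $|z|$, Lemma \ref{l4.4} gives $|u|\le g+C$. Thus $|u|\le C$, and
$u=0$ by Lemma \ref{l2.4}. Let $b_p$ be the multivalued holomorphic function
with $|b_p|=e^{-G(\cdot,p)}$, and let $\chi_p$ be its character. We have shown
that $\xi^p/b_p$ is a unit section, that is,
\begin{equation}\label{4.8}
\alpha(q^p)=\alpha(q)\chi_p^{-1}.
\end{equation}

\emph{Surjectivity.} A nonempty closed subsemigroup of a compact group is a
group. In view of \eqref{4.8}, it therefore suffices to show that the
$\chi_p$ generate a dense subgroup of $\bbT(X)$. By Pontryagin duality, we must
show that a cycle $\gamma$ with $\chi_p(\gamma)=1$ for all such $p$ is a
boundary.

Represent $\gamma$ by smooth closed curves in general position. Let
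$2\pi u(p)$ be the period along $\gamma$ of the harmonic conjugate of
$G(\cdot,p)$. The function $u$ is continuous on $X\backslash\gamma$, jumps by
one across each arc of $\gamma$ according to its orientation, and tends to
zero at $\partial X$. By assumption it is integer-valued on a dense set. So it
is locally constant, and it vanishes on every component of
$X\backslash\gamma$ whose closure meets $\partial X$.

Every other component is a component of $\Sigma\backslash\gamma$ and is
relatively compact in $X$. Indeed, otherwise it would contain a whole
component of the part of $\Sigma$ over $\{|z|>R\}$ for large $R$. It would
then contain points over $\calE$, but these lie on $\partial X$. Hence
$\gamma$ is, up to sign, the boundary of the finite chain which takes each
component with multiplicity $u$.
\end{proof}

Finally, we consider \eqref{1.5}. It defines a jointly continuous global flow
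$S_t$ on $\calQ$ which preserves smoothness. This is Bourgain's theorem
\cite{Bo93}. Its proof uses only the $L^4$ Strichartz estimate, the
trilinearity of the nonlinearity, and the conservation of $\|q\|$, and so
applies to matrices without change.

\begin{corollary}\label{c4.7}
Let $\calI$ be the isospectral set of a regular potential. Then
$S_t\calI=\calI$, and there is a homomorphism $\varpi:H_1(X,\bbZ)\to\bbR$ such
that
\begin{equation}\label{4.9}
\alpha(S_tq)(\gamma)=e^{it\varpi(\gamma)}\alpha(q)(\gamma), \quad
q\in\calI, \ t\in\bbR, \ \gamma\in H_1(X,\bbZ).
\end{equation}
In particular, for a dense $G_\delta$ of initial data in $\calQ$, the solution
of \eqref{1.5} is almost periodic in time with values in $\calQ/\calG$, and
its intensity $\tr(qq^*)$ is almost periodic in time with values in
$L^1(\bbR/\bbZ)$.
\end{corollary}
\begin{proof}
For smooth data, \eqref{1.5} is the compatibility condition of \eqref{1.1} and
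a linear equation in $t$ whose coefficients are periodic in $x$. Hence $T_q$
evolves by similarity, and a joint solution of the two linear equations which
is a Floquet solution at $t=0$ remains one. Formula \eqref{4.7}, formed with a
joint solution, maps solutions of \eqref{1.5} to solutions of \eqref{1.5} (see
\cite{SSR13}). Thus $D_{S_tq}=D_q$ and $S_t(q^p)=(S_tq)^p$. By continuity,
both identities extend to all $q\in\calI$.

Since $S_t$ commutes with $\calG$, Theorem \ref{t4.6} transfers it to a
continuous flow on $\bbT(X)$. By \eqref{4.8}, this flow commutes with a dense
group of translations, and hence with all translations. It is therefore a
continuous one-parameter group of translations, which is \eqref{4.9}. The last
assertion follows from Lemma \ref{l4.2} and the continuity of $\alpha^{-1}$.
\end{proof}

\end{document}
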